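\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diag}{\operatorname{diag}}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Failure of the Beale--Kato--Majda criterion for the Euler equations in critical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Beale--Kato--Majda criterion is false at the critical level of regularity. In $\R^3$ we construct a solution of the incompressible Euler equations which belongs to all the critical Besov spaces $B^{1+3/p}_{p,1}$, $1<p\le\infty$, and to the generalized Campanato space $\LL^1_{1(p,1)}$ of Chae and Wolf, up to a finite time. At that time its Lipschitz norm blows up, although the vorticity stays continuous and arbitrarily small. In $\R^2$, where solutions in the critical Besov spaces are global, we prove that solutions in $\LL^1_{1(p,1)}$ can blow up in finite time. We also find the exact Osgood type condition on the Campanato norms of the initial vorticity which excludes this.

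\medskip
\noindent{\bf keywords:} Euler equations, Beale--Kato--Majda criterion, critical Besov space, generalized Campanato space, finite time blow-up
\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\in\{2,3\}$ and $T>0$. This paper is concerned with the incompressible Euler equations
\begin{equation}\label{euler}
\partial_tv+(v\cdot\nabla)v=-\nabla\Pi,\qquad\nabla\cdot v=0\quad\text{in }\R^n\times(0,T),
\end{equation}
with initial velocity $v_0$. The pressure is denoted by $\Pi$ and the vorticity by $\omega=\nabla\times v$. According to Beale, Kato and Majda \cite{BKM}, a solution in $H^s(\R^n)$, $s>1+n/2$, can be continued beyond $T$ provided that
\begin{equation}\label{bkm}
\int_0^T\|\omega(t)\|_\infty\,dt<\infty.
\end{equation}
The space $L^\infty$ may be replaced here by $BMO$ or by $\dot B^0_{\infty,\infty}$ \cite{KT,KOT}. These results rest on logarithmic inequalities, which require more regularity than the local theory does.

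Indeed, \eqref{euler} is locally well-posed in the critical Besov spaces $B^{1+n/p}_{p,1}$ \cite{Vi,Ch,PP,BCD}, and Chae and Wolf \cite{CW} extended this to a larger space of Campanato type. To recall it, let $\mathcal P_N$ denote the polynomials of degree at most $N$, and put
\[
\osc_{p,N}(f;x,r)=\inf_{P\in\mathcal P_N}|B(x,r)|^{-1/p}\|f-P\|_{L^p(B(x,r))}.
\]
The space $\LL^1_{1(p,1)}$ consists of those $v$ for which
\[
|v|_{\LL^1_{1(p,1)}}=\sup_{x\in\R^n}\sum_{j\in\Z}2^{-j}\osc_{p,1}(v;x,2^j)<\infty,
\]
and its norm is this quantity plus $\|v\|_{L^p(B(0,1))}$. For $p\le q$ one has
\begin{equation}\label{emb}
B^{1+n/p}_{p,1}\hookrightarrow B^{1+n/q}_{q,1}\hookrightarrow B^1_{\infty,1}\hookrightarrow\LL^1_{1(p,1)}\hookrightarrow C^{0,1}.
\end{equation}

In the critical Besov spaces the known continuation criteria ask for integrability in time of $\|\nabla v\|_\infty$ or of $\|\omega\|_{\dot B^0_{\infty,1}}$ \cite{Ch,BCD}. To our knowledge it has been open whether \eqref{bkm} suffices when $n=3$. This gap is pointed out by Abidi, Hmidi and Keraani \cite{AHK}, who had to bypass it in their study of axisymmetric flows. Similarly, the criterion of Chae and Wolf \cite[Theorem 4]{CW} assumes that $v_0$ also lies in a space of smoothness $1+\delta$. Our aim is to show that such an assumption cannot be removed.

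\begin{main}[{\bf Blow-up with bounded vorticity in $\R^3$}]\label{thm1}
For every $\eps>0$ there exist $T_*\in(0,1)$ and a solution $v$ of \eqref{euler} on $\R^3\times[0,1]$ with the following properties.
\begin{itemize}
\item[(i)] $v\in C([0,T_*);B^{1+3/p}_{p,1}(\R^3))$ for every $1<p\le\infty$.
\item[(ii)] $\int_0^{T_*}\|\nabla v(t)\|_\infty\,dt=\infty$.
\item[(iii)] $\omega$ is continuous on $\R^3\times[0,1]$, $v\in C([0,1];B^{5/2}_{2,q}(\R^3))$ for every $q>1$, and
\[
\sup_{0\le t\le1}\big(\|\omega(t)\|_\infty+\|v(t)\|_{H^{5/2}}\big)\le\eps.
\]
\end{itemize}
\end{main}

\begin{rem}
1. By (ii) and \eqref{emb}, the solution blows up at $T_*$ in each of the spaces in (i), in particular in $B^{5/2}_{2,1}$, and also in $\LL^1_{1(p,1)}$. By (iii) we have $\omega\in C([0,1];\dot B^0_{\infty,q})$ for all $q>1$. Thus the last index in the criterion of \cite{Ch} cannot be raised.

2. Singularities for \eqref{euler} in $\R^3$ are known for $C^{1,\alpha}$ data \cite{El,CMZ}, and recent preprints obtain them for smooth data \cite{OA,Zh,ABC}. Those data are subcritical, so the vorticity necessarily violates \eqref{bkm}. The ill-posedness results \cite{BL1,BL2,EJ,EM,SK} concern spaces in which there is no local theory. In Theorem \ref{thm1} the solution is the unique local solution in a space of well-posedness.

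3. Our construction does not reach the endpoint $p=1$, which we leave open.
\end{rem}

We next turn to the plane, where \eqref{bkm} always holds. Here solutions remain Lipschitz for all time if the vorticity is Dini continuous \cite{Ko}, or if $v_0$ lies in a critical Besov space \cite{Vi,HK}; see also \cite{DJ}. We show that the Campanato scale contains the transition from global regularity to blow-up. For the vorticity we use the seminorms of $\LL^0_{1(p,0)}$,
\[
[\omega]_p=\sup_{x\in\R^2}\sum_{j\in\Z}\osc_{p,0}(\omega;x,2^j).
\]
They increase with $p$, and $[\omega]_4$ controls $|v|_{\LL^1_{1(\infty,1)}}$ (Lemma \ref{elliptic}). Given a bounded and compactly supported $\omega_0$, let $v$ be the global solution of Yudovich \cite{Yu}, and put
\[
T_*=\sup\Big\{T\ge0:\int_0^T\|\nabla v(t)\|_\infty\,dt<\infty\Big\}.
\]
For a nondecreasing function $\theta:[4,\infty)\to(0,\infty]$ with $\theta(4)<\infty$ we set
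\[
J(\theta)=\sum_{k\ge2}\frac{2^k}{\theta(2^k)},\qquad\text{so that}\qquad J(\theta)=\infty\iff\int_4^\infty\frac{dp}{\theta(p)}=\infty.
\]

\begin{main}[{\bf Sharp criterion for global regularity in $\R^2$}]\label{thm2}
There are absolute constants $c,C>0$ such that the following holds.
\begin{itemize}
\item[(i)] Let $\omega_0$ be bounded and compactly supported, with
\begin{equation}\label{theta}
[\omega_0]_p\le\theta(p)\quad\text{for all }p\ge4.
\end{equation}
Then $T_*\ge cJ(\theta)$, and $v\in L^\infty(0,T;\LL^1_{1(\infty,1)})$ for all $T<T_*$. If $T_*<\infty$, then $\int_0^{T_*}\|\nabla v\|_\infty\,dt=\infty$.
\item[(ii)] Let $J(\theta)<\infty$ and $\eps>0$. There is a continuous, compactly supported $\omega_0$ which is smooth outside the origin, satisfies \eqref{theta} and $|\omega_0|\le\eps$, and for which $v(t)$ is not Lipschitz for any $t\ge CJ(\theta)$.
\end{itemize}
\end{main}

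\begin{rem}
All data obeying \eqref{theta} have global Lipschitz solutions if and only if $\int^\infty dp/\theta(p)=\infty$. Compactly supported Dini continuous vorticities satisfy $[\omega_0]_p=O(p)$. The growth $p\log p$ still gives global regularity, and $p\log^{1+\delta}p$ does not.
\end{rem}

In particular, the local solutions of \cite{CW} need not be global even in two dimensions.

\begin{main}[{\bf Blow-up in $\LL^1_{1(p,1)}(\R^2)$}]\label{thm3}
There is a divergence free $v_0\in C^1(\R^2)\cap L^2(\R^2)$ with compactly supported vorticity such that $0<T_*<\infty$,
\[
v\in C([0,T_*);\LL^1_{1(p,1)}(\R^2))\quad\text{for all }1\le p\le\infty,\qquad\int_0^{T_*}\|\nabla v\|_\infty\,dt=\infty.
\]
\end{main}

\begin{rem}
The closest result we know is that of Elgindi, Murray and Said \cite{EMS}, in which a planar solution leaves a class of local well-posedness in finite time. The vorticity there is unbounded from the start.
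\end{rem}

Let us describe the method and its origins. A small vorticity spread over many scales can produce a large strain at one point. This goes back to Bahouri and Chemin \cite{BC} and is the basis of \cite{BL1,EJ}; see \cite{BaCh} for a recent use in three dimensions. To leading order, each scale feels only the linear flow generated by the larger ones. This is the idea behind the key lemma of Kiselev and \v{S}ver\'ak \cite{KS} and behind Elgindi's fundamental model \cite{El}. Building a singularity from successive layers, each amplified by the previous ones, is the strategy of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}.

Here every layer is divided into a very large number of pieces of tiny amplitude, placed at separated scales. The vorticity then stays small, whereas the strains add up. The deformation at the origin obeys a Goursat problem in the time and scale variables (Section \ref{sec3}). The main point for Theorem \ref{thm1} is an estimate for this problem (Lemma \ref{step}). If one axis is stretched by the factor $e^X$, then a layer of exponentially small critical norm can stretch a second axis by the factor $e^{X^{7/5}}$. The two axes then exchange their roles.

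\section{Notations and preliminary lemmas}

Unless stated otherwise, $c$ and $C$ are absolute positive constants. We write $\|\cdot\|_p$ for the norm of $L^p$, $B(r)=B(0,r)$, and $H^\infty=\bigcap_kH^k$. The Leray projection is $\PP$. With the usual dyadic blocks $\Delta_l$, $l\ge-1$, the norm of $f$ in $B^s_{p,q}$ is the $\ell^q$ norm of the sequence $2^{sl}\|\Delta_lf\|_p$. In the plane we put $K(x)=(-x_2,x_1)/(2\pi|x|^2)$.

We use the following known facts. For the first see \cite{Ch} and \cite[Section 7.1]{BCD}, and for the second \cite{Yu} and \cite[Chapter 8]{MB}.

\begin{thm}\label{known}
1. Let $E=B^{1+3/p}_{p,1}(\R^3)$ with $1<p<\infty$, or $E=H^\infty(\R^3)$. Every divergence free $v_0\in E$ generates a unique maximal solution $v\in C([0,T_*);E)$ of \eqref{euler}, with $T_*>0$. If $T_*<\infty$, then $\int_0^{T_*}\|\nabla v\|_\infty\,dt=\infty$.

2. Every bounded and compactly supported $\omega_0$ on $\R^2$ generates a unique global solution $v=K*\omega$ with bounded, compactly supported vorticity. Its flow $\Phi_t$ consists of area preserving homeomorphisms, and $\omega(t)=\omega_0\circ\Phi_t^{-1}$. The solutions with mollified data are smooth and converge to $v$ locally uniformly.
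\end{thm}

The rest of this section concerns $n=2$ and is needed only for Theorems \ref{thm2} and \ref{thm3}.

\begin{lem}\label{elliptic}
If $\omega$ is bounded and compactly supported and $v=K*\omega$, then
\[
\|\nabla v\|_\infty+|v|_{\LL^1_{1(\infty,1)}}\le C[\omega]_4.
\]
\end{lem}

\begin{proof}
Fix $x$, and put $E(r)=r^{-1}\osc_{\infty,1}(v;x,r)$ and $O(r)=\osc_{4,0}(\omega;x,r)$. Let $\bar\omega$ be a constant realizing $O(r)$, and let $w=K*((\omega-\bar\omega)1_{B(x,r)})$. H\"older's inequality gives $\|w\|_\infty\le CrO(r)$. In $B(x,r)$ the field $v-w$ is divergence free with constant curl, hence harmonic. The interior estimate for its second derivatives yields
\[
E(\kappa r)\le C\kappa E(r)+C\kappa^{-1}O(r),\qquad0<\kappa\le\tfrac12.
\]
Fix $\kappa=2^{-m}$ with $C\kappa\le\frac12$. Since $v$ is bounded, $E(r)\to0$ as $r\to\infty$. Iteration gives $E(2^j)\le C\sum_{k\ge1}2^{-k}O(2^{j+mk})$, and so $\sum_jE(2^j)\le C[\omega]_4$.

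Let $\varphi_r$ be a standard mollifier supported in $B(r)$. Convolution with $\nabla(\varphi_r-\varphi_{2r})$ annihilates affine functions, so $|\nabla v*\varphi_r(x)-\nabla v*\varphi_{2r}(x)|\le CE(2r)$. As $\nabla v*\varphi_r\to0$ for $r\to\infty$, summation gives $|\nabla v*\varphi_{2^j}|\le C[\omega]_4$ for all $j$. Now let $j\to-\infty$.
\end{proof}

\begin{lem}\label{transport}
If $V(t)=\int_0^t\|\nabla v\|_\infty\,dt'$ is finite, then
\[
[f\circ\Phi_t^{-1}]_p\le\big(2e^{V(t)}\big)^{2/p}[f]_p.
\]
\end{lem}

\begin{proof}
Choose an integer $m$ with $e^{V(t)}\le2^m<2e^{V(t)}$. The map $\Phi_t^{-1}$ preserves area and sends $B(x,2^j)$ into $B(\Phi_t^{-1}(x),2^{j+m})$. Hence
\[
\osc_{p,0}(f\circ\Phi_t^{-1};x,2^j)\le2^{2m/p}\osc_{p,0}(f;\Phi_t^{-1}(x),2^{j+m}),
\]
and it remains to sum over $j$.
\end{proof}

For a bounded, compactly supported $f$ we put
\[
I_f(r)=\frac1\pi\int_{|y|>r}\frac{y_1y_2}{|y|^4}f(y)\,dy.
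\]
Polar coordinates show that
\begin{equation}\label{Idiff}
|I_f(r)-I_f(r')|\le\|f\|_{L^\infty(B(r'))}\log(r'/r),\qquad r<r'.
\end{equation}
If the support of $f$ has measure at most $\pi$, it follows that
\begin{equation}\label{Ibound}
|I_f(r)|\le\|f\|_\infty\big(1+\log^+(1/r)\big).
\end{equation}
The next lemma is a crude form of the key lemma of \cite{KS}. We write $\bar x=(x_1,-x_2)$.

\begin{lem}\label{linear}
Let $\omega$ be bounded, compactly supported and odd in each variable, and let $v=K*\omega$. For $0<2|x|\le R$,
\[
\big|v(x)-I_\omega(|x|)\bar x\big|\le C|x|\Big(\|\omega\|_{L^\infty(B(R))}+\frac{|x|}R\|\omega\|_\infty\Big).
\]
\end{lem}

\begin{proof}
The region $|y|\le2|x|$ contributes at most $C|x|\|\omega\|_{L^\infty(B(R))}$ to $v(x)$. For $|y|>2|x|$ we have
\[
K(x-y)=K(-y)+\nabla K(-y)x+O(|x|^2|y|^{-3}).
\]
By the symmetry of $\omega$, the first term contributes zero and the second contributes $I_\omega(2|x|)\bar x$. We split the remainder at $|y|=R$ and conclude with \eqref{Idiff}.
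\end{proof}

\section{Insertion of small scales into a smooth solution}\label{sec3}

In this section and the next one, $n=3$. Let $R_1,R_2,R_3$ be the reflections in the coordinate planes. A vector field $v$ is \emph{symmetric} if $v(R_\alpha x)=R_\alpha v(x)$ for $\alpha=1,2,3$. By uniqueness, \eqref{euler} preserves this property.

\begin{defin}
1. An \emph{admissible solution} is a symmetric solution $v\in C([0,1];H^\infty)$ of \eqref{euler}. For such $v$ we have $v(0,t)=0$, and the matrix $A(t)=\nabla v(0,t)$ is diagonal and trace free. In particular $\omega(0,t)=0$. We define $\ell[v]=(\ell_1,\ell_2)$ by
\[
\ell_\alpha(t)=\int_0^t\partial_\alpha v_\alpha(0,t')\,dt',\qquad\alpha=1,2.
\]

2. A \emph{profile} is a function $m\in C_c^\infty(\R^3)$ with $m\ge0$ and $m\not\equiv0$, which is even in each variable and supported in $\{1\le|\xi|\le4,\ \xi_3\ne0\}$.
\end{defin}

To a profile $m$ we associate
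\begin{equation}\label{phi}
\phi(x)=-\int\sin(\xi\cdot x)\frac{m(\xi)}{\xi_3}\,d\xi,\qquad w_0=\PP(\phi e_3).
\end{equation}
The Schwartz function $\phi$ is even in $x_1,x_2$ and odd in $x_3$. Hence $w_0$ is symmetric.

Let $v$ be admissible, $\ell=\ell[v]$, and $M(t)=\diag(e^{\ell_1},e^{\ell_2},e^{-\ell_1-\ell_2})$, so that $\dot M=AM$. The operator $\partial_t+Ay\cdot\nabla+A$ annihilates $e^{\ell_1+\ell_2}\phi(M^{-1}y)e_3$. Since $A$ is a symmetric matrix, it also maps gradients to gradients. Consequently
\begin{equation}\label{w}
w(y,t)=\PP\big[e^{\ell_1+\ell_2}\phi(M^{-1}y)e_3\big]
\end{equation}
solves the linearized equations
\begin{equation}\label{lin}
\partial_tw+(Ay\cdot\nabla)w+Aw=-\nabla\Pi_1,\qquad\nabla\cdot w=0,\qquad w(0)=w_0.
\end{equation}
This is a superposition of the classical Kelvin modes (cf.\ \cite{CC}). The Fourier transform of $w(t)$ is smooth and has compact support away from the origin. Hence the Schwartz seminorms of $w(t)$ are bounded in terms of $m$ and $|\ell(t)|$.

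Put $\eta=M^{-1}\xi$. Since $\PP(\sin(\eta\cdot y)e_3)=\sin(\eta\cdot y)(e_3-\eta_3\eta/|\eta|^2)$, we obtain
\begin{equation}\label{strain}
\partial_\alpha w_\alpha(0,t)=F_\alpha(\ell(t)),\qquad\alpha=1,2,
\end{equation}
where
\begin{equation}\label{F}
F_\alpha(\ell)=\int\frac{e^{2\ell_1+2\ell_2-2\ell_\alpha}\,\xi_\alpha^2}{e^{-2\ell_1}\xi_1^2+e^{-2\ell_2}\xi_2^2+e^{2\ell_1+2\ell_2}\xi_3^2}\,m(\xi)\,d\xi.
\end{equation}
The map $F=(F_1,F_2)$ is smooth on $\R^2$, and
\begin{equation}\label{Fpos}
0<F_\alpha(\ell)\le e^{-2\ell_\alpha}\int\frac{\xi_\alpha^2}{\xi_3^2}\,m(\xi)\,d\xi.
\end{equation}

We first insert one small piece.

\begin{lem}\label{insert}
Let $m$ be a profile and $\Gamma\ge1$. There are $a_0,C_0>0$, depending only on $m$ and $\Gamma$, with the following property. Let $v$ be admissible with $|\nabla v|\le\Gamma$ on $\R^3\times[0,1]$, and let $0<a\le a_0$. Then for all sufficiently small $r>0$, depending on $v$ and $a$, there is an admissible solution of the form
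\[
\tilde v(x,t)=v(x,t)+r\,(aw+z)(x/r,t),
\]
where $w$ is given by \eqref{w}, $z(0)=0$, and $\sup_{t\le1}\|z(t)\|_{H^3}\le C_0a^2$.
\end{lem}

\begin{proof}
Here the constants depend on $m$ and $\Gamma$, and we assume $a_0\le1$. Let $\tilde v$ be the maximal $H^\infty$ solution with datum $v(0)+arw_0(\cdot/r)$. Put
\[
U(y,t)=r^{-1}v(ry,t),\qquad W(y,t)=r^{-1}(\tilde v-v)(ry,t),\qquad z=W-aw.
\]
Both $U$ and $U+W$ solve \eqref{euler}. Using \eqref{lin} we find
\[
\partial_tz+((U+W)\cdot\nabla)z+(z\cdot\nabla)(U+aw)+\nabla\Pi_2=-a^2(w\cdot\nabla)w-aQ,
\]
where $\nabla\cdot z=0$, $z(0)=0$ and
\[
Q=((U-Ay)\cdot\nabla)w+(w\cdot\nabla)(U-Ay).
\]
With a constant $C_v$ depending on $v$ we have, for $r\le1$,
\[
|U-Ay|\le C_vr|y|^2,\qquad|\nabla U-A|\le C_vr|y|,\qquad|D^kU|\le C_vr\quad(2\le k\le4).
\]
Since $w$ is bounded in the Schwartz class, for small $r$ we get $\|Q(t)\|_{H^3}\le a$ and $\|D^kU(t)\|_\infty\le\Gamma$ for $1\le k\le4$ and $t\le1$.

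We now perform the $H^3$ energy estimate. The fields $U$ and $W$ are divergence free, so the transport term enters only through commutators. For $|\beta|\le3$,
\[
\|[\partial^\beta,(U+W)\cdot\nabla]z\|_2\le C(\Gamma+\|W\|_{H^3})\|z\|_{H^3}.
\]
Therefore
\[
\frac d{dt}\|z\|_{H^3}\le C(1+\|z\|_{H^3})\|z\|_{H^3}+Ca^2.
\]
If $a_0$ is small, Gronwall's lemma gives $\|z(t)\|_{H^3}\le C_0a^2\le1$ as long as $\tilde v$ exists and $t\le1$. Thus $\nabla\tilde v$ stays bounded, and $\tilde v$ exists on $[0,1]$ by Theorem \ref{known}.
\end{proof}

Repeated insertion is a difference scheme for the Goursat problem
\begin{equation}\label{goursat}
\partial_s\partial_t\ell=F(\ell),\qquad\ell(0,t)=\ell^0(t),\qquad\ell(s,0)=0,\qquad(s,t)\in[0,1]^2.
\end{equation}

\begin{thm}\label{realize}
Let $m$ be a profile, and let $v$ be an admissible solution such that both components of $\ell^0=\ell[v]$ are nonnegative. Then \eqref{goursat} has a unique solution $\ell$. For all $\eps>0$ and $q>1$ there is an admissible solution $\tilde v$, with vorticity $\tilde\omega$, such that for $0\le t\le1$
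\begin{align}
&\Big|\frac d{dt}\ell[\tilde v](t)-\partial_t\ell(1,t)\Big|\le\eps,\label{r1}\\
&\|\tilde v(t)-v(t)\|_{B^{5/2}_{2,q}}+\|\tilde\omega(t)-\omega(t)\|_\infty\le\eps,\label{r2}\\
&\|\tilde v(0)-v(0)\|_{B^{1+3/p}_{p,1}}\le C_p\|\phi\|_p\qquad\text{for all }1<p<\infty.\label{r3}
\end{align}
The constant $C_p$ depends only on $p$.
\end{thm}

\begin{proof}
1. Let $E=C([0,1];\R^2)$. For $g(s)=\partial_t\ell(s,\cdot)$, problem \eqref{goursat} is the ordinary differential equation
\[
g'=\mathcal F(g),\qquad g(0)=\dot\ell^0,\qquad\mathcal F(g)(t)=F\Big(\int_0^tg\,dt'\Big)
\]
in $E$. The map $\mathcal F$ is Lipschitz on bounded sets. By \eqref{Fpos}, $\ell$ stays in $[0,\infty)^2$, where $F$ is bounded. So there is a unique solution for $0\le s\le1$.

2. Let $L=1+\max_s\|g(s)\|_E$. There is $C_1=C_1(m,L)$ such that the field \eqref{w} satisfies $|\nabla w|\le C_1$ whenever $\|\dot\ell\|_E\le L$. Put $\Gamma=\sup|\nabla v|+C_1+1$. Let $N$ be a large integer and $a=1/N$. In the rest of the proof, $C$ may depend on $m$ and $v$, but not on $N$ or on the radii chosen below.

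Starting from $v^{(0)}=v$, we obtain $v^{(k+1)}$ from $v^{(k)}$ by Lemma \ref{insert} with a radius $r_k$, where $r_0\le1$ and $r_{k+1}\le r_k/2$. Thus
\begin{equation}\label{incr}
v^{(k+1)}-v^{(k)}=r_k\,(aw^{(k)}+z^{(k)})(\cdot/r_k).
\end{equation}
We write $g_k=\frac d{dt}\ell[v^{(k)}]$, and continue as long as $k<N$, $\|g_k\|_E\le L$ and $|\nabla v^{(k)}|\le\Gamma$. By \eqref{strain} and the embedding $H^3\hookrightarrow C^1$,
\[
\|g_{k+1}-g_k-a\mathcal F(g_k)\|_E\le Ca^2,\qquad\sup|\nabla v^{(k+1)}|\le\sup|\nabla v^{(k)}|+C_1a+Ca^2.
\]
The sequence $g(ka)$ also satisfies the first inequality. The discrete Gronwall lemma therefore gives $\|g_k-g(ka)\|_E\le Ca$. For large $N$, both bounds required for the iteration thus persist up to $k=N$, and $\tilde v=v^{(N)}$ satisfies \eqref{r1}.

3. Let $\Omega_k=\nabla\times(v^{(k)}-v)$. By \eqref{incr},
\[
\big|\Omega_{k+1}(x,t)-\Omega_k(x,t)-a(\nabla\times w^{(k)})(x/r_k,t)\big|\le Ca^2.
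\]
Choose $\rho$ such that $|\nabla\times w^{(k)}(y,t)|\le a$ for $|y|\ge\rho$ and $t\le1$. The function $\Omega_k$ is continuous and vanishes at $x=0$. We may therefore take $r_k$ so small that $|\Omega_k|\le a$ on $B(\rho r_k)\times[0,1]$. Considering this ball and its complement separately, we get
\[
\sup|\Omega_{k+1}|\le\max\{\sup|\Omega_k|,\,Ca\}+Ca^2.
\]
Hence $\sup|\Omega_N|\le Ca$.

4. Since $\|aw^{(k)}+z^{(k)}\|_{H^3}\le Ca$, scaling in \eqref{incr} yields
\[
2^{5l/2}\|\Delta_l(\tilde v-v)(t)\|_2\le Ca\sum_{k<N}\min\big\{(2^lr_k)^{5/2},(2^lr_k)^{-1/2}\big\}.
\]
The radii are lacunary, so the right-hand side is at most $Ca$ for each $l$. Its sum over $l$ is at most $CaN=C$. Its $\ell^q$ norm is therefore at most $Ca^{1-1/q}$. Together with Step 3, this gives \eqref{r2} for large $N$.

5. Finally, $\tilde v(0)-v(0)=\sum_{k<N}ar_kw_0(\cdot/r_k)$. The spectrum of $w_0$ lies in $1\le|\xi|\le4$. Hence for $r\le1$
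\[
\|rw_0(\cdot/r)\|_{B^{1+3/p}_{p,1}}\le C_p\|w_0\|_p\le C_p\|\phi\|_p.
\]
As $aN=1$, this proves \eqref{r3}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We begin with the choice of the profiles. Fix even functions $\chi,\psi\in C_c^\infty(\R)$ as follows: $\chi\ge0$ is supported in $1\le|\zeta|\le2$ and has integral one, while $0\le\psi\le1$ is supported in $(-2,2)$ and equals one on $[-1,1]$. For $Z\ge2$ let
\[
h_Z(\zeta)=\psi(\zeta)-\psi(2e^Z\zeta).
\]
Then $0\le h_Z\le1$, $h_Z=0$ for $|\zeta|\le e^{-Z}/2$, and $h_Z=1$ for $e^{-Z}\le|\zeta|\le1$. Given $\{i,j\}=\{1,2\}$, $b>0$ and $0<\delta\le1$, we consider
\begin{equation}\label{m}
m(\xi)=b\,\chi(\xi_i)\,\delta^{-1}\chi(\xi_j/\delta)\,h_Z(\xi_3).
\end{equation}

\begin{lem}\label{profile}
For the profile \eqref{m} and $\ell\in[0,\infty)^2$ we have
\begin{align}
&F_i(\ell)\le7be^{\ell_j},\qquad F_j(\ell)\le\min\big\{7be^{\ell_i},\,16\delta^2be^{Z-2\ell_j}\big\},\label{up}\\
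&F_i(\ell)\ge\tfrac19be^{\ell_j}\qquad\text{if}\quad\delta e^{\ell_i}\le e^{\ell_j}\quad\text{and}\quad2\ell_i+\ell_j\le Z-1.\label{low}
\end{align}
If $\delta=1$, then $\|\phi\|_p\le C_pbe^{Z/p}$.
\end{lem}

\begin{proof}
With $\sigma=2\ell_i+\ell_j$, formula \eqref{F} becomes
\[
F_i(\ell)=e^{\ell_j}\int\frac{e^\sigma\xi_i^2}{\xi_i^2+e^{2\ell_i-2\ell_j}\xi_j^2+e^{2\sigma}\xi_3^2}\,m(\xi)\,d\xi.
\]
The integral of the fraction over $\xi_3\in\R$ is at most $\pi|\xi_i|\le2\pi$. This gives the bound for $F_i$ in \eqref{up}, and in the same way the first bound for $F_j$. The second one follows from \eqref{Fpos}, because $\xi_j^2\le4\delta^2$ and $\int\zeta^{-2}h_Z\,d\zeta\le4e^Z$.

Under the hypotheses of \eqref{low}, we restrict the integral to $e^{-\sigma}/2\le|\xi_3|\le e^{-\sigma}$. This set has length $e^{-\sigma}$. On it $h_Z=1$, and on the support of $m$ the fraction is at least $e^\sigma/9$. This proves \eqref{low}.

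Let $\Psi(x)=\int\zeta^{-1}\sin(\zeta x)\psi(\zeta)\,d\zeta$. This function is odd, and $\Psi'=\hat\psi$ is a Schwartz function with integral $2\pi$. So $\Psi-\pi\operatorname{sgn}\in L^p(\R)$. For $\delta=1$ we have
\[
\phi(x)=-b\,\hat\chi(x_1)\hat\chi(x_2)\big(\Psi(x_3)-\Psi(e^{-Z}x_3/2)\big),
\]
and the last assertion follows.
\end{proof}

\begin{defin}
Let $X\ge1$, $Y=X^{3/4}$ and $\{i,j\}=\{1,2\}$. An admissible solution $v$, with $\ell=\ell[v]$, is \emph{of type $(X,j)$} if $\dot\ell_1,\dot\ell_2\ge0$ on $[0,1]$ and there is $\tau\in(0,\frac12]$ such that
\[
\ell_j(\tau)=X,\qquad\ell_i(\tau)\le Y/2,\qquad\dot\ell_1,\dot\ell_2\le e^Y\quad\text{on }[0,\tau].
\]
\end{defin}

Note that if $\dot\ell^0_\alpha\ge0$ in Theorem \ref{realize}, then $\partial_t\ell_\alpha(1,\cdot)$ has a positive minimum, by \eqref{Fpos}. For small $\eps$ the components of $\ell[\tilde v]$ are therefore again nondecreasing.

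\begin{lem}\label{start}
Let $X$ be sufficiently large. For all $\eps>0$ and $q>1$ there is an admissible solution $v$ of type $(X,1)$ with $\|v(t)\|_{B^{5/2}_{2,q}}+\|\omega(t)\|_\infty\le\eps$ on $[0,1]$.
\end{lem}

\begin{proof}
We apply Theorem \ref{realize} to the zero solution, with the profile \eqref{m} given by
\[
i=1,\quad j=2,\quad b=20X,\quad Z=40b+2,\quad16\delta^2be^Z=\tfrac12.
\]
Let $\ell$ solve \eqref{goursat}. By \eqref{up} we have $F_2\le\frac12$, so $\ell_2\le\frac12$. Then $F_1\le20b$, so $\ell_1\le20b$. Since $\delta\le e^{-20b}$, \eqref{low} applies on the whole square. Hence
\[
\tfrac{20}9X\le\partial_t\ell_1(1,t)\le400X,\qquad0<\partial_t\ell_2(1,t)\le\tfrac12.
\]
In particular $\ell_1(1,\frac12)\ge\frac{10}9X$. For large $X$ and small $\eps$ the claim follows from \eqref{r1} and \eqref{r2}.
\end{proof}

The following lemma is the central step.

\begin{lem}\label{step}
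Let $X$ be larger than a suitable absolute constant, and let $v$ be of type $(X,j)$. For all $\eps>0$ and $q>1$ there is an admissible solution $\tilde v$ of type $(X^{7/5},i)$ which satisfies \eqref{r2} and
\begin{equation}\label{cost}
\|\tilde v(0)-v(0)\|_{B^{1+3/p}_{p,1}}\le C_p\exp\big(5X^{3/4}-(1-\tfrac1p)X\big),\qquad1<p<\infty.
\end{equation}
\end{lem}

\begin{proof}
We use Theorem \ref{realize} with the profile \eqref{m}, where
\[
Y=X^{3/4},\qquad b=e^{2Y-X},\qquad Z=X+3Y,\qquad\delta=1.
\]
Then \eqref{cost} follows from \eqref{r3} and Lemma \ref{profile}. Let $\ell^0=\ell[v]$, let $\tau$ be as in the definition of the type, and let $\ell$ solve \eqref{goursat}. Both components of $\ell$ are nondecreasing in $s$ and in $t$. Put
\[
G(t)=b\int_0^te^{\ell_j^0(t')}\,dt'.
\]
For large $X$ we have
\begin{equation}\label{Gsmall}
G(t)\le be^{X/2}\le1\qquad\text{whenever }\ell_j^0(t)\le X/2.
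\end{equation}
On the other hand, since $\dot\ell_j^0\le e^Y$ on $[0,\tau]$,
\begin{equation}\label{Glarge}
G(\tau)\ge be^{-Y}\int_0^\tau e^{\ell_j^0}\dot\ell_j^0\,dt=be^{-Y}(e^X-1)\ge\tfrac12e^Y.
\end{equation}

1. {\it The axis $j$ is hardly affected.} We claim that on $[0,1]\times[0,\tau]$
\begin{equation}\label{boot}
\ell_j(s,t)\le\ell_j^0(t)+1,\qquad\ell_i(s,t)\le Y/2+20sG(t),\qquad F_j(\ell(s,t))\le\tfrac12.
\end{equation}
Suppose that the first inequality holds on $[0,1]\times[0,t_*]$ for some $t_*\le\tau$. On this rectangle \eqref{up} gives $F_i\le20\dot G$, which implies the second inequality. If $\ell_j^0(t)\le X/2$, then $\ell_i(s,t)\le Y$ by \eqref{Gsmall}, and so
\[
F_j\le7be^Y=7e^{3Y-X}.
\]
If $\ell_j^0(t)\ge X/2$, then
\[
F_j\le16be^{Z-X}=16e^{5Y-X}.
\]
In both cases the third inequality holds. It yields $\ell_j\le\ell_j^0+\frac12$ on the rectangle, and \eqref{boot} follows by continuity.

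2. {\it The axis $i$ overtakes it.} Let $t\le\tau$ be such that $G(t)\ge Y$. Then $\ell_j^0(t)>X/2$ by \eqref{Gsmall}. For $0\le s\le Y/(40G(t))$, we infer from \eqref{boot} that
\[
\ell_i(s,t)\le Y\le\ell_j(s,t),\qquad2\ell_i(s,t)+\ell_j(s,t)\le2Y+X+1\le Z-1.
\]
For these $s$, \eqref{low} gives $F_i(\ell(s,t))\ge\dot G(t)/9$. For the other $s$ we use $F_i>0$. Integrating \eqref{goursat} in $s$, we obtain
\[
\partial_t\ell_i(1,t)\ge\frac Y{360}\,\frac{\dot G(t)}{G(t)}.
\]
By \eqref{Glarge} and $Y^2=X^{3/2}$, it follows for large $X$ that
\begin{equation}\label{gain}
\ell_i(1,\tau)\ge\frac Y{360}\log\frac{e^Y}{2Y}\ge X^{7/5}+1.
\end{equation}

3. Put $X'=X^{7/5}$ and $Y'=(X')^{3/4}=X^{21/20}$. By \eqref{up} and \eqref{boot}, for $t\le\tau$,
\[
\ell_j(1,t)\le X+1,\qquad\partial_t\ell_j(1,t)\le e^Y+1,\qquad\partial_t\ell_i(1,t)\le e^Y+20e^{2Y}.
\]
For large $X$ the first bound is at most $Y'/2-1$, and the other two are at most $e^{Y'}-1$. We may assume that $\eps$ is small. Then \eqref{r1} and \eqref{gain} show that the $i$-th component of $\ell[\tilde v]$ takes the value $X'$ at some time $\tau'\le\tau$, and that $\tilde v$ is of type $(X',i)$.
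\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}.}
1. Fix a large $X_0$, and put $X_{k+1}=X_k^{7/5}$ and $q_k=1+\frac1{k+1}$. Let $j_k=1$ for even $k$ and $j_k=2$ for odd $k$, and set $v^{-1}=0$. Lemmas \ref{start} and \ref{step} provide admissible solutions $v^k$ of type $(X_k,j_k)$, $k\ge0$, with
\begin{equation}\label{cauchy}
\sup_{t\le1}\Big(\|v^k-v^{k-1}\|_{B^{5/2}_{2,q_k}}+\|\omega^k-\omega^{k-1}\|_\infty\Big)\le\eps_k.
\end{equation}
Here $\eps_k>0$ may be chosen after $v^0,\dots,v^{k-1}$ are known.

Since $\int_0^{1/2}\partial_{j_k}v^k_{j_k}(0,t)\,dt\ge X_k$ and $v^k$ is smooth, there is $\rho_k>0$ such that
\begin{equation}\label{quot}
\int_0^{1/2}\frac{|v^k(\rho_ke_{j_k},t)|}{\rho_k}\,dt\ge X_k-1.
\end{equation}
The spaces $B^{5/2}_{2,q_k}$ embed uniformly into $H^{5/2}\hookrightarrow L^\infty$. We can therefore choose $\eps_k\le2^{-k}$ so small that, on $[0,1]$,
\begin{align*}
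&\|v^k-v^{k-1}\|_{H^{5/2}}+\|\omega^k-\omega^{k-1}\|_\infty\le2^{-k-1}\eps,\\
&\|v^k-v^{k-1}\|_\infty\le2^{-k}\min_{l<k}\rho_l\qquad(k\ge1).
\end{align*}

2. As $q_k\to1$, \eqref{cauchy} shows that $v^k$ converges in $C([0,1];B^{5/2}_{2,q})$ for every $q>1$, and that $\omega^k$ converges uniformly. The limit $v$ solves \eqref{euler} and satisfies (iii). Moreover $v(0,t)=0$ and $|v-v^k|\le\rho_k$. Hence \eqref{quot} gives $\int_0^{1/2}\|\nabla v\|_\infty\,dt\ge X_k-2$ for all $k$, that is,
\begin{equation}\label{infinite}
\int_0^{1/2}\|\nabla v(t)\|_\infty\,dt=\infty.
\end{equation}

3. Let $1<p\le2$. The right-hand sides of \eqref{cost} with $X=X_k$ are summable, so $v(0)\in B^{1+3/p}_{p,1}$. Let $u\in C([0,T_p);B^{1+3/p}_{p,1})$ be the maximal solution with this datum. It is continuous in time with values in $H^{5/2}\cap C^{0,1}$. The $L^2$ energy estimate gives
\[
\|v^k(t)-u(t)\|_2\le\|v^k(0)-v(0)\|_2\exp\int_0^t\|\nabla u\|_\infty\,dt'.
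\]
Thus $u=v$ for $t<\min\{T_p,1\}$. By \eqref{infinite} we must have $T_p\le\frac12$. Theorem \ref{known} now shows that $\int_0^T\|\nabla v\|_\infty\,dt$ is finite for $T<T_p$ and infinite for $T=T_p$. Hence $T_*=T_p\in(0,\frac12]$ does not depend on $p$. This proves (ii), and (i) for $p\le2$. The remaining cases follow from \eqref{emb}. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec5}

From now on $n=2$. We write $b_k=2^k/\theta(2^k)$ and $J=J(\theta)=\sum_{k\ge2}b_k$.

\medskip
\noindent{\bf Proof of (i).} Assume first that $\omega_0$ is smooth, and let $V$ be as in Lemma \ref{transport}. If $V(t)\le2^k$ with $k\ge2$, then Lemmas \ref{elliptic} and \ref{transport} give
\[
\dot V(t)\le C[\omega(t)]_4\le C[\omega(t)]_{2^k}\le C\theta(2^k).
\]
So $V$ needs at least the time $cb_k$ to pass from $2^{k-1}$ to $2^k$. Given $T<cJ$, choose $N$ with $\theta(2^N)<\infty$ and $T\le c\sum_{k=2}^Nb_k$. Then $V(T)\le2^N$, and $\|\nabla v\|_\infty\le C\theta(2^N)$ on $[0,T]$.

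By Minkowski's inequality, mollification does not increase $[\,\cdot\,]_p$. By Theorem \ref{known}, the same bound therefore holds for general $\omega_0$, and $T_*\ge cJ$. For every $T$ with $V(T)<\infty$, Lemmas \ref{elliptic} and \ref{transport} bound $[\omega]_4$ and $|v|_{\LL^1_{1(\infty,1)}}$ on $[0,T]$. If $T_*$ and $V(T_*)$ were both finite, we would have $[\omega(T_*)]_4<\infty$. We could then apply the lower bound for the lifespan at time $T_*$, with $\theta=\infty$ on $(4,\infty)$. This contradicts the definition of $T_*$. \qed

\medskip
\noindent{\bf Proof of (ii).}
1. {\it Symmetric solutions.} Let $\omega_0$ be supported in $B(1)$, odd in each variable, and such that $0\le\omega_0\le1$ in the open first quadrant $Q$. By uniqueness $\omega(t)$ has the same symmetry, and the flow preserves the axes and $Q$. Hence
\[
I(r,t)=I_{\omega(t)}(r)\qquad\text{and}\qquad S(r,t)=\int_0^tI(r,t')\,dt'
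\]
are nonnegative and nonincreasing in $r$. Put $\lambda(x)=\max\{1,\log(1/|x|)\}$. By \eqref{Ibound} and Lemma \ref{linear}, we have $|v(x,t)|\le C_1|x|\lambda(x)$ with an absolute constant $C_1$. Consequently
\begin{equation}\label{radial}
\lambda(\Phi_t(x))\le e^{C_1t}\lambda(x).
\end{equation}

2. {\it The initial vorticity.} Let $\gamma>0$ be an absolute constant to be fixed in Step 3. We may assume $\eps\le\min\{1,\gamma/J\}$. For $k\ge2$ put
\[
\beta_k=\sum_{l\ge2}2^{-|k-l|/2}b_l,\qquad A_k=\gamma2^k/\beta_k.
\]
Then $b_k\le\beta_k\le J$, $\sum_k\beta_k\le6J$, and $2^{-1/2}\le\beta_{k+1}/\beta_k\le2^{1/2}$. It follows that
\begin{equation}\label{Ak}
\gamma2^k/J\le A_k\le\gamma\theta(2^k),\qquad\sqrt2\le A_{k+1}/A_k\le2\sqrt2.
\end{equation}
Define $\sigma_k=2^k-4$, $t_2=0$ and $t_{k+1}=t_k+3\cdot2^k/A_k$. The times $t_k$ increase to a limit $t_\infty\le18J/\gamma$. Further, let
\[
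T_k=t_\infty+k,\qquad\kappa_k=e^{C_1T_k},\qquad B_k=7\kappa_k\sum_{l=2}^kA_l,\qquad P_k=T_k(B_k+1).
\]
Choose functions $\eta\in C_c^\infty((1,6))$ and $g_k\in C_c^\infty((0,4e^{-2\sigma_k}))$ with values in $[0,1]$, such that $\eta=1$ on $[2,5]$ and $g_k=1$ on $[\frac13e^{-2P_k},3e^{-2\sigma_k}]$. For a parameter $\Lambda_k\ge1$ let
\[
f_k(x)=\eta(\lambda(x)/\Lambda_k)\,g_k(x_1/x_2),\qquad x\in Q,
\]
extended so as to be odd in each variable. Then $f_k\in C_c^\infty(B(1)\setminus\{0\})$ and $|\nabla f_k(x)|\le G_k/|x|$, where $G_k$ does not depend on $\Lambda_k$.

Let $C_2$ be the constant of Lemma \ref{linear}, and put
\[
a_k=A_k/\Lambda_k,\qquad\delta_k=C_2(a_k+e^{-\Lambda_k})+a_kP_k.
\]
Starting from $\Lambda_1=a_1=1$, we choose $\Lambda_2,\Lambda_3,\dots$ successively so large that
\begin{equation}\label{choice}
\begin{gathered}
\Lambda_k>6\kappa_k\Lambda_{k-1}+P_k,\qquad a_k\le a_{k-1},\\
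a_k(1+G_k)\le2^{-k}\eps,\qquad T_k\delta_ke^{3P_k}\le10^{-2}.
\end{gathered}
\end{equation}
We define
\begin{equation}\label{data}
\omega_0=\sum_{k\ge2}a_kf_k.
\end{equation}
The supports of the $f_k$ are disjoint and shrink to the origin. So $\omega_0$ is continuous, smooth outside the origin and bounded by $\eps$, and Step 1 applies.

3. {\it Verification of \eqref{theta}.} Let $p\ge4$, $x\in\R^2$ and $r=2^j$. If $r\le|x|/2$, then $\osc_{p,0}(f_k;x,r)\le2G_kr/|x|$. The sum over these $r$ is at most $2G_k$. If $r>|x|/2$, then $B(x,r)\subset B(3r)$, and
\[
\osc_{p,0}(f_k;x,r)\le\Big(\frac{|\operatorname{supp}f_k\cap B(3r)|}{\pi r^2}\Big)^{1/p}.
\]
This expression vanishes for $3r\le e^{-6\Lambda_k}$. For $r\ge e^{-\Lambda_k}$ it is at most $(e^{-\Lambda_k}/r)^{2/p}$, and these terms add up to at most $Cp$. There remain at most $C\Lambda_k$ dyadic radii. Each contributes at most $Ce^{-2\sigma_k/p}$, because $f_k$ is supported in four sectors of opening at most $4e^{-2\sigma_k}$. By \eqref{choice} we obtain
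\begin{equation}\label{piece}
[a_kf_k]_p\le CA_ke^{-2^{k+1}/p}+C2^{-k}\eps p.
\end{equation}
If $2^l\le p<2^{l+1}$, then \eqref{Ak} gives $\eps p\le2A_l$ and
\[
\sum_kA_ke^{-2^{k+1}/p}\le A_l\sum_{k\le l}2^{(k-l)/2}+A_l\sum_{k>l}2^{3(k-l)/2}e^{-2^{k-l}}\le CA_l.
\]
Hence $[\omega_0]_p\le CA_l\le C\gamma\theta(p)$, with $C$ independent of $\gamma$. We fix $\gamma=1/C$.

4. {\it Trajectories in the $k$-th layer.} Let $t\le T_k$. By \eqref{radial}, $f_l\circ\Phi_t^{-1}$ vanishes for $|y|<e^{-6\kappa_k\Lambda_l}$. By \eqref{choice}, the layers $l<k$ thus stay outside $B(e^{-\Lambda_k})$, and $|\omega(t)|\le a_k$ in this ball. We apply \eqref{Ibound} to each layer $l<k$ and to the sum of the remaining ones. This gives
\[
I(r,t)\le\sum_{l<k}a_l(1+6\kappa_k\Lambda_l)+a_k(1+6\Lambda_k)\le B_k\qquad\text{for }r\ge e^{-6\Lambda_k}.
\]
In particular $S(r,t)\le P_k$ for these $r$. Lemma \ref{linear} with $R=e^{-\Lambda_k}$ yields
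\begin{equation}\label{almost}
|v(y,t)-I(|y|,t)\bar y|\le C_2(a_k+e^{-\Lambda_k})|y|\le|y|\qquad\text{for }|y|\le e^{-2\Lambda_k}.
\end{equation}

Now let $x\in Q$ satisfy
\begin{equation}\label{sector}
e^{-4\Lambda_k}\le r:=|x|\le e^{-3\Lambda_k},\qquad\tfrac12\le x_1/x_2\le2,
\end{equation}
and let $y(t')$, $0\le t'\le t$, be the trajectory with $y(t)=x$. As long as $\lambda(y)\in[2\Lambda_k,5\Lambda_k]$, we have $|\dot y|\le(B_k+1)|y|$, and hence $|\log(|y|/r)|\le P_k<\Lambda_k$. So $\lambda(y)$ stays in this interval on all of $[0,t]$. By \eqref{Idiff} and \eqref{almost},
\[
|\dot y-I(r,t')\bar y|\le\delta_k|y|\le\delta_ke^{P_k}r.
\]
The vector $z(t')=(e^{-S(r,t')}y_1,\,e^{S(r,t')}y_2)$ therefore satisfies $|\dot z|\le\delta_ke^{2P_k}r$. Using \eqref{choice} we get
\[
\big|y(0)-(e^{-S(r,t)}x_1,\,e^{S(r,t)}x_2)\big|\le10^{-2}e^{-P_k}r.
\]
Since $x_1,x_2\ge r/\sqrt5$, it follows that
\[
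\tfrac13e^{-2S(r,t)}\le y_1(0)/y_2(0)\le3e^{-2S(r,t)}.
\]
If $S(e^{-3\Lambda_k},t)\ge\sigma_k$, then $\sigma_k\le S(r,t)\le P_k$, so that $f_k(y(0))=1$. In that case $\omega(t)=a_k$ on the whole set \eqref{sector}. Integrating over this set and its three reflections, we conclude that for $t\le T_k$
\begin{equation}\label{ignite}
S(e^{-3\Lambda_k},t)\ge\sigma_k\quad\Longrightarrow\quad I(e^{-4\Lambda_k},t)\ge\frac4\pi\cdot\frac3{10}\,a_k\Lambda_k\ge\frac{A_k}3.
\end{equation}

5. {\it Conclusion.} We claim that $S(e^{-3\Lambda_k},t_k)\ge\sigma_k$ for all $k\ge2$. This is clear for $k=2$, as $\sigma_2=0$. If it holds for $k$, then \eqref{ignite} applies on $[t_k,T_k]$, and
\[
S(e^{-3\Lambda_{k+1}},t_{k+1})\ge S(e^{-4\Lambda_k},t_{k+1})\ge\sigma_k+(t_{k+1}-t_k)A_k/3=\sigma_{k+1}.
\]
This proves the claim.

Let $t\ge t_\infty$. For every $k\ge\max\{t,2\}$ we have $t\in[t_k,T_k]$. So \eqref{almost} and \eqref{ignite} give
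\[
\frac{|v(x,t)-v(0,t)|}{|x|}\ge\frac{A_k}3-1\qquad\text{for }|x|=e^{-4\Lambda_k}.
\]
Since $A_k\to\infty$, the field $v(t)$ is not Lipschitz. As $t_\infty\le CJ$, the proof is complete. \qed

\section{Proof of Theorem \ref{thm3}}

We take $\theta(p)=p^2$, for which $J=\frac12$, and let $\omega_0$ be given by \eqref{data}. It has mean zero and compact support, so $v_0=K*\omega_0\in L^2$. By Theorem \ref{thm2} we have $0<T_*<\infty$ and $\int_0^{T_*}\|\nabla v\|_\infty\,dt=\infty$.

Let $T<T_*$. For $t\le T$ we can write
\[
v(t)=\sum_{k\ge2}K*\big(a_kf_k\circ\Phi_t^{-1}\big).
\]
Each $f_k\circ\Phi_t^{-1}$ is Lipschitz uniformly in $t\le T$, is supported in a fixed ball, and depends continuously on $t$ in the uniform norm. It is therefore continuous in $t$ with values in $C^{1/2}$, and hence with respect to $[\,\cdot\,]_4$. By Lemma \ref{elliptic}, each term of the series is continuous in $t$ with values in $C^1\cap\LL^1_{1(\infty,1)}$.

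By \eqref{piece} we have $\sum_k[a_kf_k]_4<\infty$, and also $\sum_ka_k<\infty$. Lemmas \ref{elliptic} and \ref{transport} now show that the series converges in $C^1\cap\LL^1_{1(\infty,1)}$, uniformly on $[0,T]$. Since $\LL^1_{1(\infty,1)}\hookrightarrow\LL^1_{1(p,1)}$ for all $p$, the theorem follows. \qed

\end{document}
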